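# Nonabelian Hodge theory for constructible sheaves on singular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greb, Kebekus, Peternell and Taji matched the local systems on a projective klt variety with its semistable Higgs bundles with vanishing Chern classes. We extend this equivalence from local systems to all constructible sheaves, on projective schemes with arbitrary singularities. The objects on the Dolbeault side are Higgs sheaves for the h-topology. The equivalence is compatible with pull-back, with cohomology and with derived direct images.

## 1. Introduction

### 1.1. Nonabelian Hodge theory for constructible sheaves

By [GKPT19, Thm. 1.1], Simpson's correspondence [Sim92] between local systems and semistable Higgs bundles with vanishing Chern classes remains valid on projective klt varieties. Local systems see only part of the topology of a singular variety. They are not stable under direct images, and they miss the monodromy around the singular locus. Constructible sheaves have neither defect. Our main result extends the correspondence to these sheaves, with no assumption on the singularities.

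**Theorem 1.1** (Nonabelian Hodge correspondence for constructible sheaves, Theorem 3.2). *Let $X$ be a projective scheme over $\mathbb C$. The category of constructible sheaves of complex vector spaces on $X$ is equivalent to the category of constructible Higgs sheaves on $X$. The equivalence commutes with pull-back and matches local systems with locally free Higgs sheaves. If $X$ is klt, its restriction to local systems is the correspondence of [GKPT19].*

Here a Higgs sheaf is an $\mathcal O$-module for Voevodsky's h-topology, equipped with a Higgs field. It is constructible if it is quasi-coherent and is given, generically along each subvariety, by an iterated extension of stable parabolic Higgs bundles with vanishing Chern numbers and purely imaginary residues; see Definition 3.1. The definition prescribes no gluing data between strata. The specialisation maps of a constructible sheaf are recovered from the module structure.

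### 1.2. Cohomology and direct images

The Higgs sheaf also computes the cohomology of the constructible sheaf.

**Theorem 1.2** (Dolbeault theorem, Theorem 3.4). *If a constructible sheaf $F$ on a projective scheme $X$ corresponds to $(\mathcal E,\theta)$, then there are natural isomorphisms*
$$H^k(X^{an},F)\cong\mathbb H^k\bigl(X_h,\ \mathcal E\xrightarrow{\theta}\mathcal E\otimes\Omega^1\xrightarrow{\theta}\mathcal E\otimes\Omega^2\to\cdots\bigr).$$
*More generally, the formation of this complex commutes with the derived direct image along any morphism of projective schemes.*

### 1.3. Optimality of results

Theorem 1.1 covers every constructible sheaf on every projective scheme. Quasi-projective schemes are included through extension by zero. Non-algebraic Kähler spaces are not treated.

Some change in the notion of Higgs sheaf is unavoidable. The projective cone over an elliptic curve is simply connected but carries a non-zero reflexive one-form, so the definition of [GKPT19] gives too many objects there. On smooth varieties, the structure sheaf of a point has non-trivial self-extensions, while the constructible skyscraper sheaf has none. The h-topology removes both problems. For instance, if $Z\subset X$ is closed with complement $j:U\to X$, then $j_!\mathbb C$ corresponds to the ideal $\mathcal I_Z$, and $\mathcal I_Z=\mathcal I_Z^2$ because functions have square roots h-locally.

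### 1.4. Relation to earlier work

The theorem of [GKPT19] was extended to the smooth locus of a klt variety in [GKPT20], and to compact Kähler klt spaces and their smooth loci in [ZZZ26]. Simpson [Sim11] describes local systems on singular proper varieties by Higgs bundles on a simplicial resolution. On quasi-projective manifolds, semisimple local systems are treated by Mochizuki [Moc06, Moc07]. Tran [Tra26] handles non-semisimple local systems with unipotent local monodromy on curves. All of these results concern local systems.

Unlike [GKPT19], we rely on Mochizuki's theory, including his mixed twistor D-modules [Moc15]. The statements used are collected in Fact 4.2. The idea of passing from the de Rham to the Dolbeault side by splitting mixed twistor structures appears in [BBT24] and [Tra26]. Universal extensions are used as in [DE22]. Differential forms in the h-topology were developed by Huber and Jörder [HJ14]. Modelling extension by zero by an idempotent ideal is familiar from almost ring theory [GR03] and from the Riemann–Hilbert correspondence of Bhatt and Lurie in positive characteristic [BL19].

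### 1.5. Structure of the paper

Section 2 introduces parabolic bundles and their extension by zero. Section 3 contains the precise statements. Section 4 treats local systems on the complement of a normal crossing divisor, keeping track of their boundary values. Section 5 constructs the functor. Sections 6 and 7 prove the two main theorems.

## 2. Notation and elementary facts

### 2.1. Global conventions

Schemes are separated and of finite type over $\mathbb C$, apart from spectra of valuation rings. Points are closed unless called generic. A *stratification* of $X$ is a finite chain of closed subsets $X=Z_0\supset Z_1\supset\cdots\supset\emptyset$ whose *pieces* $X_a=Z_a\setminus Z_{a+1}$ are smooth and irreducible. The category $\mathsf{Cons}_X$ consists of the sheaves of $\mathbb C$-vector spaces on $X^{an}$ that are local systems of finite rank on the pieces of some stratification.

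A *log pair* $(Y,D)$ is a connected projective manifold with a reduced snc divisor $D=\sum D_i$. We write $j:U=Y\setminus D\to Y$. Its *strata* $S$ are the connected components of the sets $\bigcap_{i\in I}D_i\setminus\bigcup_{i\notin I}D_i$, and we write $I=I(S)$. Each $(\bar S,\partial S)$ is again a log pair. A morphism $f:(Y',D')\to(Y,D)$ must satisfy $f^{-1}(D)\subseteq D'$.

A log pair mapping to a stratified projective scheme $X$ is *adapted* if each stratum maps into a single piece. By Hironaka's theorem, every piece is the open stratum of an adapted log pair.

A *chart* at $y\in Y$ is a sufficiently small affine neighbourhood $B$ with étale coordinates $z_1,\dots,z_n$ centred at $y$, such that $D\cap B=\{z_1\cdots z_l=0\}$. Adjoining $r$-th roots of $z_1,\dots,z_l$ gives the Galois cover $B_r\to B$. Inequalities in $\mathbb R^l$ are meant in every coordinate. We write $\mathbf 1_i$ for the $i$-th unit vector and $\mathbf 1=\sum\mathbf 1_i$, and $\epsilon$ denotes a small positive number. A *pointed curve* $(C,o)$ is smooth and connected. We complete it to a log pair with $o$ in the boundary when necessary.

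### 2.2. Parabolic bundles

A *parabolic bundle* on $(Y,D)$ is an algebraic vector bundle $E$ on $U$ with subsheaves $E_a\subset j_*E$, where $a=(a_i)$ is a real vector. On charts, we require a frame $e_k$ with *weights* $\alpha_k\in(-1,0]^l$ such that
$$E_a=\bigoplus_k\mathcal O_B\,z^{\lceil\alpha_k-a\rceil}e_k .$$
Set $E_{<a}=E_{a-\epsilon\mathbf 1}$. Tensor products, duals and pull-backs are defined through frames. On a pointed curve, the *order* of a section is the infimum of the $a$ for which it lies in $E_a$ at $o$.

For a stratum $S$, the quotients $E_a/\sum_{i\in I(S)}E_{a-\epsilon\mathbf 1_i}$, with $a_i=0$ for $i\in I(S)$, form a parabolic bundle $\mathrm{gr}^SE$ on $\bar S$. A frame is given by those $e_k$ whose weights vanish in the directions $I(S)$. If $y\in S$ and if $\gamma:(C,o)\to(Y,y)$ meets $U$, then pull-back of sections gives an injection
$$\gamma^*:\mathrm{gr}^SE(y)\hookrightarrow\mathrm{gr}^o(\gamma^*E).\tag{A}$$

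A *parabolic $\lambda$-connection* is an integrable $\lambda$-connection mapping each $E_a$ to $E_a\otimes\Omega^1_Y(\log D)$. For $\lambda=0$ this is a parabolic Higgs field. The residues $\mathrm{Res}_i$, $i\in I(S)$, act on $\mathrm{gr}^SE$. Their joint kernel $K_SE$ inherits a $\lambda$-connection, and the functor $K_S$ is left exact. For $y\in S$, write $E\langle y\rangle$ for the fibre of $K_SE$ at $y$.

**Notation 2.1** (Categories on a log pair).

- $\mathsf P^0(Y,D)$ consists of the iterated extensions of slope-stable parabolic Higgs bundles whose residues have purely imaginary eigenvalues and which satisfy $\text{par-ch}_1\cdot A^{n-1}=\text{par-ch}_2\cdot A^{n-2}=0$. Here $A$ is ample. Its choice is irrelevant by Fact 4.2(2).
- $\mathsf P^1(Y,D)$ consists of the parabolic connections for which the eigenvalues of $\mathrm{Res}_i$ on $E_a/E_{a-\epsilon\mathbf 1_i}$ have real part $-a_i$.

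For $D=0$, the first category is that of semistable Higgs bundles with vanishing Chern classes [Sim92, Thm. 2]. By [Del70], we identify the second with the category of local systems $L$ on $U$. Then $K_SL=(j_*L)|_S$ and $L\langle y\rangle=(j_*L)_y$, and (A) restricts germs of sections to the curve.

Both categories are abelian of finite length, with kernels and cokernels computed on the sheaves $E_a$. For $\mathsf P^0$, this follows from [Rin76, §1.2], since non-zero maps between the stable objects are isomorphisms. Lifting frames shows that short exact sequences split locally as parabolic bundles. With $H^k(E)=\mathbb H^k(Y,E_0\otimes\Omega^\bullet_Y(\log D))$, we therefore have
$$\mathrm{Hom}(E',E)=H^0(E'^*\otimes E),\qquad \mathrm{Ext}^1(E',E)=H^1(E'^*\otimes E).$$

### 2.3. The h-topology

The site $X_h$ consists of the schemes over $X$, with the topology generated by Zariski covers and proper surjections. Pull-back of sheaves is restriction. Let $\mathcal O$ and $\Omega^p$ be the sheafifications of functions and Kähler forms, and let $\nu$ be the projection to the Zariski site.

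**Fact 2.2** (Basic properties, [Voe96], [HJ14], [GK15]).

1. *If $X$ is smooth, then $R\nu_*\Omega^p=\Omega^p_X$. If $X$ is klt, then $\nu_*\Omega^p=\Omega^{[p]}_X$.*
2. *Cohomology commutes with filtered colimits and has Mayer–Vietoris sequences for abstract blow-ups. For sheaves of $\mathbb C$-vector spaces and quotients by a finite group $\Gamma$, we have $H^k(T/\Gamma,-)=H^k(T,-)^\Gamma$.*
3. *Let $R$ be a valuation ring over $X$ with algebraically closed fraction field. Set $\mathcal E_R=\varinjlim\mathcal E(T)$, over all factorisations $\operatorname{Spec}R\to T\to X$. These stalks form a conservative family of points of $X_h$.*

The letter $R$ always denotes such a ring. We have $\mathcal O_R=R$ and $\Omega^p_R=\Omega^p_{R/\mathbb C}$. The latter is flat, because $R$ is a filtered union of smooth algebras. Call an $\mathcal O$-module *quasi-coherent* if $\mathcal E_R\otimes_RR'\to\mathcal E_{R'}$ is bijective for all maps $R\to R'$ over $X$. This property is h-local and stable under extensions.

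Let $\iota:Z\to X$ be closed and $\mathcal I_Z=\ker(\mathcal O\to\iota_*\mathcal O)$. If the ideal of $Z$ generates $gR$, then $\mathcal I_Z$ has stalk $\mathfrak p=\bigcup_r g^{1/r}R$, and $(\iota_*\mathcal G)_R=\mathcal G_{R/\mathfrak p}$, read as zero if $\mathfrak p=R$. Thus $\iota_*$ is exact, and every quasi-coherent $\mathcal E$ fits into an exact sequence
$$0\to\mathcal I_Z\mathcal E\to\mathcal E\to\iota_*(\mathcal E|_Z)\to0.\tag{B}$$
Since $\mathfrak p=\mathfrak p^2$, we have $\Omega^p_R\otimes R/\mathfrak p=\Omega^p_{R/\mathfrak p}$. Hence $\iota_*\mathcal G\otimes\Omega^p=\iota_*(\mathcal G\otimes\Omega^p)$.

### 2.4. Extension by zero

The statements here are local on $Y$ and do not use projectivity.

**Definition 2.3** (Extension by zero). Let $E$ be a parabolic bundle. For $T\to Y$, let $E^!(T)$ consist of those sections of $E\otimes\mathcal O$ over $T\times_YU$ that have negative order on every pointed curve $(C,o)\to T$ with generic point over $U$ and with $o$ over $D$.

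**Lemma 2.4** (Local description). *On a chart, $E^!$ is generated h-locally by the sections $z^qe_k$ with $q\in\mathbb Q^l$ and $q>\alpha_k$. It is flat and quasi-coherent, and the functor $E\mapsto E^!$ is exact. For a morphism of log pairs, $(f^*E)^!=\mathcal I_{D'}\cdot E^!|_{Y'}$.*

*Proof.* The $z^qe_k$ are sections of $E^!$. Conversely, let $\sum s_ke_k\in E^!(T)$. We may assume that $T$ is smooth and connected, and that the preimage of $D$ is a divisor. Transversal curves show that $\mathrm{ord}_G s_k>\sum_i\alpha_{k,i}\,\mathrm{ord}_Gz_i$ for each of its components $G$. These finitely many inequalities persist for some rational $q>\alpha_k$. Then $s_k/z^q$ is regular on a finite normal cover of $T$.

The stalk $E^!_R$ is therefore $\bigoplus_k\bigcup_{q>\alpha_k}z^qR\,e_k$, or zero if some $z_i$ with $i\le l$ vanishes in $R$. In both cases each summand is the colimit of copies of $R$ under multiplication by $z^{q-q'}$, as $q$ decreases strictly to $\alpha_k$. The remaining assertions follow from this description. ∎

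**Lemma 2.5** (Cohomology). *We have $R\nu_*(E^!\otimes\Omega^p)=E_{<0}\otimes\Omega^p_Y(\log D)$.*

*Proof.* For the trivial line bundle, $E^!=\mathcal I_D$. The sheaf $\mathcal I_D\otimes\Omega^p$ is resolved by the Čech complex of the direct images of $\Omega^p$ from $Y$, the $D_i$, the $D_i\cap D_j$, and so on. Exactness holds on stalks, where the ideals $\mathcal I_{D_i}$ are totally ordered. By Fact 2.2(1), $R\nu_*$ turns this complex into the usual resolution of $\Omega^p_Y(\log D)(-D)$.

In general, work on a chart with $E$ of rank one and weight $\alpha$. Then $E^!=\bigcup_{q>\alpha}z^q\mathcal I_D$. On $B_r$, with $rq$ integral, $z^q\mathcal I_D\cong\mathcal I_D$. Apply the first case on $B_r$ and take Galois invariants. This shows that $z^q\mathcal I_D\otimes\Omega^p$ has no higher cohomology on $B$, and that its sections are those of $z^{\lfloor q\rfloor+\mathbf 1}\Omega^p_B(\log D)$. Now let $q$ decrease to $\alpha$. ∎

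**Lemma 2.6** (Restriction to strata). *Suppose that $\mathcal E$ is an iterated extension of sheaves $\iota_*E_S^!$, with $E_S$ a parabolic bundle on $(\bar S,\partial S)$. A section of $\mathcal E\otimes\Omega^p$ that vanishes over every stratum is zero.*

*Proof.* By induction, it suffices to treat $\mathcal E=E^!$. The stalk $(E^!\otimes\Omega^p)_R$ is zero unless the generic point of $R$ lies over $U$. In that case it is torsion free and injects into the stalk at the fraction field. ∎

## 3. The nonabelian Hodge correspondence for constructible sheaves

### 3.1. Main result

**Definition 3.1** (Constructible Higgs sheaves). A *Higgs sheaf* on a projective scheme $X$ is an $\mathcal O$-module $\mathcal E$ on $X_h$ with a linear map $\theta:\mathcal E\to\mathcal E\otimes\Omega^1$ satisfying $\theta\wedge\theta=0$. It is *constructible* if $\mathcal E$ is quasi-coherent and the following holds. For every irreducible closed $Z\subseteq X$, there are a log pair $(Y,D)$, a birational morphism $Y\to Z$, an object $E\in\mathsf P^0(Y,D)$, and an isomorphism
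$$\mathcal I_D\cdot\mathcal E|_Y\cong E^!$$
that respects the Higgs fields over $U$. With all linear maps commuting with $\theta$ as morphisms, these form the category $\mathsf{CHiggs}_X$.

**Theorem 3.2** (Nonabelian Hodge correspondence for constructible sheaves). *For every projective scheme $X$, there is an equivalence $\eta_X:\mathsf{Cons}_X\to\mathsf{CHiggs}_X$ with the following properties.*

1. *It is exact as a functor to $\mathcal O$-modules, and it commutes with pull-back along all morphisms, compatibly with composition.*
2. *A sheaf $F$ is a local system if and only if $\eta_X(F)$ is locally free on $X_h$.*
3. *If $X$ is klt and $F$ is a local system, then $\eta_X(F)$ is the h-sheafification of the Higgs bundle assigned to $F$ in [GKPT19, Thm. 3.4].*

By Fact 2.2(1), h-sheafification is fully faithful on the Higgs bundles of a klt space. Theorem 3.2 is proved in Section 6.

### 3.2. Derived categories and direct images

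Nori [Nor02] showed that the natural functor $D^b(\mathsf{Cons}_X)\to D^b_c(X,\mathbb C)$ is an equivalence. This gives a description of all constructible complexes, perverse sheaves among them.

**Corollary 3.3** (Derived correspondence). *There is an equivalence $D^b_c(X,\mathbb C)\simeq D^b(\mathsf{CHiggs}_X)$.* ∎

Regard $\Omega^\bullet$ as a sheaf of dg algebras with zero differential. As the $\Omega^p$ are flat, $\Phi(F)=(\eta_X(F)\otimes\Omega^\bullet,\theta)$ defines a triangulated functor from $D^b_c(X,\mathbb C)$ to the derived category of dg $\Omega^\bullet$-modules. It commutes with pull-back.

**Theorem 3.4** (Direct images). *For every morphism $f:X'\to X$ of projective schemes and every $F\in D^b_c(X',\mathbb C)$, the adjunction map $\Phi(Rf_*F)\to Rf_*\Phi(F)$ is an isomorphism. In particular, $H^k(X'^{an},F)\cong\mathbb H^k(X'_h,\Phi(F))$.*

Theorem 3.4 is proved in Section 7.

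## 4. Local systems on log pairs and their boundary values

This section establishes the following statement.

**Theorem 4.1** (Correspondence with boundary values). *For every log pair, there are an equivalence $\eta:\mathsf P^1(Y,D)\to\mathsf P^0(Y,D)$ and identifications $L\langle y\rangle=\eta(L)\langle y\rangle$ for all $y\in Y$, natural in $L$, with the following properties.*

1. *For morphisms of log pairs, $\eta(f^*L)=f^*\eta(L)$, compatibly with the identifications over the open strata. For pointed curves, the maps (A) for $L$ and $\eta(L)$ agree on $L\langle y\rangle$.*
2. *We have $\eta(K_SL)=K_S\eta(L)$, and this parabolic bundle is locally a direct summand of $\mathrm{gr}^S\eta(L)$. For $S'\subseteq\bar S$, we have $K_{S'}K_S=K_{S'}$ on both categories, compatibly with the identifications.*
3. *For $D=0$, the functor $\eta$ is Simpson's.*

### 4.1. Preparation for the proof: mixed twistor structures

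A *mixed twistor structure* [Sim97] is a vector bundle $H$ on $\mathbb P^1$ with an increasing filtration $W$ such that $\mathrm{gr}^W_kH$ is a sum of copies of $\mathcal O(k)$. These form an abelian category, and the fibre functors $H\mapsto H_\lambda$ are exact.

We need a twistor form of Deligne's splitting; compare [BBT24, Lem. 4.15]. Inside $H(*\infty)$, set
$$\Lambda_k=\sum_{i\ge0}(W_{k-i}H)\bigl((-k+\max(i-1,0))\cdot\infty\bigr),\qquad H^{(k)}=H^0(\mathbb P^1,\Lambda_k).$$
The top graded piece of $\Lambda_k$ is trivial, and the others are sums of copies of $\mathcal O(-1)$. Hence $\bigoplus H^{(k)}$ trivialises $H$ over $\mathbb A^1$. We obtain a functorial isomorphism
$$c:H_1\to H_0.$$
It respects tensor products, because $\Lambda_k(H)\otimes\Lambda_{k'}(H')\subseteq\Lambda_{k+k'}(H\otimes H')$.

Let $\mathsf M(Y,D)$ be the category of admissible, graded-polarisable variations of mixed twistor structure on $(Y,D)$, in the sense of [Moc15, §9.1], whose graded pieces come from tame, purely imaginary harmonic bundles.

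**Fact 4.2** (Mochizuki).

1. *[Moc15, §§5.1, 9.1]. The category $\mathsf M(Y,D)$ is abelian, contains the constant variations, and is stable under tensor products, duals and pull-back. Near each real value of $\lambda$, the family of $\lambda$-connections underlying an object $V$ extends canonically to a holomorphic family $\mathcal V$ of parabolic $\lambda$-connections. This extension is exact and commutes with the operations above. Write $V^\lambda$ for its member at $\lambda\in\{0,1\}$.*
2. *[Moc06, Thm. 1.4], [Moc07, Thm. 25.28]. If $V$ is pure, then $V^\lambda$ is a semisimple object of $\mathsf P^\lambda(Y,D)$. Every simple object arises in this way.*
3. *[Moc15, Ch. 8, §9.4]. On a chart, the summand of $\mathrm{gr}^S\mathcal V$ on which the residues are nilpotent is the extension of an admissible variation $\psi_SV$ on $\bar S$. Its twistor gluing is induced by that of $V$ on multivalued flat sections. The residues define morphisms $N_i$ to a Tate twist. For any $m_i>0$, the weight filtration of $\psi_SV$ is the monodromy filtration of $\sum m_iN_i$ relative to $W$. Moreover, $\psi_{S'}\psi_SV=\psi_{S'}V$.*
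4. *[Moc15, §§5.3, 7.2, 9.1, 10.3, 11.1, 14.3]. The category $\mathsf M(Y,D)$ is a full subcategory, closed under extensions, of the algebraic mixed twistor D-modules on $U$. The map $p:U\to\mathrm{pt}$ induces adjoint functors $(p^*,p_*)$ on bounded derived categories, and the $\mathcal H^kp_*V$ are mixed twistor structures. They are the direct images of $V[*D]$, whose underlying module is locally $\mathcal R\otimes_{\mathcal R_{\log}}\mathcal V_{\mathbf 1}$. Here $\mathcal R$ and $\mathcal R_{\log}$ are the algebras generated by $\lambda T_Y$ and $\lambda T_Y(-\log D)$.*

In (4), we place variations in degree zero. Closure under extensions is an instance of the description of smooth mixed twistor D-modules by admissible variations, admissibility being testable on curves.

The purely imaginary condition enters as follows. A weight $a$ and residue eigenvalue $\beta\in\sqrt{-1}\,\mathbb R$ at $\lambda=0$ become, at real $\lambda$, the same weight $a$ and the eigenvalue $\beta(1+\lambda^2)-a\lambda$. So the summand in (3) is the part with $(a,\beta)=(0,0)$ at both $\lambda=0$ and $\lambda=1$. By (1) and (2), $V^\lambda\in\mathsf P^\lambda(Y,D)$ for every $V$.

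**Lemma 4.3** (Boundary values). *The joint kernel $K_SV$ of the $N_i$ is an object of $\mathsf M(\bar S,\partial S)$. It satisfies $(K_SV)^\lambda=K_S(V^\lambda)$ and $K_{S'}K_SV=K_{S'}V$. Write $V\langle y\rangle$ for its fibre at $y\in S$. For a pointed curve, the maps (A) are induced by a morphism of mixed twistor structures $V\langle y\rangle\to(\gamma^*V)\langle o\rangle$.*

*Proof.* A change of coordinates acts on $\psi_SV$ through exponentials of the $N_i$. It thus acts trivially on the joint kernel and on the polarised graded pieces, so $K_SV$ is defined globally. The two identities follow from exactness and Fact 4.2(3).

Let $m_i>0$ be the multiplicity of $\gamma^*D_i$ at $o$, for $i\in I(S)$. In coordinates, $(\psi_SV)_y$ is a direct summand of $\psi_o\gamma^*V$, compatibly with $W$ and with the gluing. The nilpotent operator of $\psi_o\gamma^*V$ restricts to $\sum m_iN_i$. By Fact 4.2(3), the inclusion respects weight filtrations. Restrict it to the joint kernel. ∎

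### 4.2. Preparation for the proof: universal extensions

**Lemma 4.4** (Cohomology in low degrees). *Let $V\in\mathsf M(Y,D)$ and $\lambda\in\{0,1\}$.*

1. *There is a morphism $H\to V$ from a constant variation such that $H_\lambda\to H^0(V^\lambda)$ is onto.*
2. *There is a monomorphism $V\to\widetilde V$ such that $H^1(V^\lambda)\to H^1(\widetilde V^\lambda)$ is zero.*

*Proof.* We first identify $(\mathcal H^kp_*V)_\lambda$ with $H^k(V^\lambda)$, using the Koszul argument of [CM99]. The logarithmic Spencer complex
$$\mathcal R\otimes\textstyle\bigwedge^\bullet T_Y(-\log D)\otimes\mathcal V_{\mathbf 1}$$
has cokernel $\mathcal R\otimes_{\mathcal R_{\log}}\mathcal V_{\mathbf 1}$. For the order filtration, its associated graded is the Koszul complex of the regular sequence of symbols $z_1\zeta_1,\dots,z_l\zeta_l,\zeta_{l+1},\dots,\zeta_n$, tensored with a locally free sheaf. The Spencer complex is therefore a locally free resolution.

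It follows that the de Rham complex of $V[*D]$ is quasi-isomorphic to $\mathcal V_0\otimes\Omega^\bullet_Y(\log D)$. All direct images of this complex on the $\lambda$-line are locally free, by Fact 4.2(4). They thus commute with base change. This gives the identification, naturally in $V$.

For (1), take $H=\mathcal H^0p_*V$ and the counit $p^*H\to V$. By adjunction, it is surjective on $\mathcal H^0p_*$.

For (2), represent $p_*V$ by a complex of mixed twistor structures, and let $H'$ be its object of one-cocycles. The map $H'[-1]\to p_*V$ is adjoint to the class of an extension
$$0\to V\to\widetilde V\to p^*H'\to0.$$
The composite $H'[-1]\to p_*\widetilde V$ vanishes by adjunction. As $H'\to\mathcal H^1p_*V$ is onto, (2) follows. ∎

**Lemma 4.5** (Enough variations). *Every object of $\mathsf P^\lambda(Y,D)$ embeds into some $V^\lambda$.*

*Proof.* We use induction on the length. After a push-out, it suffices to treat an extension $0\to V^\lambda\to E\to P^\lambda\to0$ with $P$ pure. Apply Lemma 4.4(2) to obtain $P^*\otimes V\hookrightarrow Q$, and let $\widetilde V$ be the push-out of
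$$P\otimes Q\hookleftarrow P\otimes P^*\otimes V\to V.$$
Then $V$ embeds into $\widetilde V$, and $P^*\otimes V\to P^*\otimes\widetilde V$ factors through $Q$. The extension class of $E$ therefore dies in $\mathrm{Ext}^1(P^\lambda,\widetilde V^\lambda)$. Hence $E$ embeds into $\widetilde V^\lambda\oplus P^\lambda$. ∎

### 4.3. Proof of Theorem 4.1

*Step 1: Matching subobjects.* Let $E\subseteq V^\lambda$. By Lemma 4.5, $E$ is the kernel of some $\varphi:V^\lambda\to V'^\lambda$. Left exactness shows that $K_SE\in\mathsf P^\lambda(\bar S,\partial S)$ and that $E\langle y\rangle=\ker\varphi\langle y\rangle$.

Lemma 4.4(1), applied to $V^*\otimes V'$, gives a morphism $u:H\otimes V\to V'$ and a vector $h\in H_\lambda$ with $\varphi=u^\lambda(h\otimes-)$. Transport $h$ by $c^{\pm1}$ to $h'\in H_{1-\lambda}$, and set $\varphi'=u^{1-\lambda}(h'\otimes-)$. The maps $H\otimes V\langle y\rangle\to V'\langle y\rangle$ are morphisms of mixed twistor structures, so $c$ intertwines $\varphi\langle y\rangle$ and $\varphi'\langle y\rangle$.

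Thus $c$ identifies $E\langle y\rangle$ with $(\ker\varphi')\langle y\rangle$ for every $y\in Y$. We say that $E$ and $\ker\varphi'$ are *matched*. A subobject is determined by its fibre at one point of $U$. Matching is therefore an order-preserving bijection between the subobjects of $V^1$ and those of $V^0$.

*Step 2: The equivalence.* Suppose that $L,E$ are matched in $V$, and $L',E'$ in $V'$. The graph of a morphism $L\to L'$ is matched with a subobject of $E\oplus E'$. Looking at fibres, we see that this is the graph of a morphism $E\to E'$ with the same effect on all spaces $\langle y\rangle$. The argument is symmetric. Together with Lemma 4.5, it gives the equivalence $\eta$. Applied to identity maps, it shows that $\eta$ and the identifications do not depend on the choice of $V$.

*Step 3: Pull-back and boundary values.* Apply $f^*$ or $K_S$ to the morphism $u$ of Step 1. This shows that both functors preserve matched pairs. Items (1) and (2) now follow from Lemma 4.3 and the functoriality of $c$. For the direct summand property, note that $K_SE\subseteq K_SV^0\subseteq(\psi_SV)^0\subseteq\mathrm{gr}^SV^0$ are all locally split.

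*Step 4: The compact case.* Let $D=0$. The spaces $V_y^{(k)}$ form $C^\infty$-bundles, identified with the harmonic bundles underlying $\mathrm{gr}^W_kV$. Denote the usual operators of these harmonic bundles by $D'$ and $D''$.

The twistor connection $\mathbb D$ preserves $W$ and has a simple pole at $\lambda=\infty$. It thus sends sections of $V^{(k)}$ to one-forms with values in $H^0(\Lambda_k(\infty))$. This space contains $\lambda V^{(k)}\oplus\bigoplus_{i\le k}V^{(i)}$, and equals it by a dimension count. Hence
$$\mathbb D=D''+\beta+\lambda D',$$
where the form $\beta$ lowers weights and does not depend on $\lambda$. Flatness gives $D'\beta=0$.

Simpson's equivalence [Sim92, §3] is defined by pairing the Higgs operator $D''+\beta$ with the flat connection $D'+D''+\beta$ on the same bundle, for exactly such $\beta$. So it pairs $V^0$ with $V^1$, identifying fibres by $c$. It then also pairs matched subobjects. ∎

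## 5. From constructible sheaves to Higgs sheaves

Let $F\in\mathsf{Cons}_X$, with $X$ projective. We write $F$ also for its pull-backs. On a pointed curve $(C,o)$ over $X$, let $L$ be the local system that $F$ defines on a dense open subset. Restriction of germs gives the specialisation map
$$\mathrm{sp}:F_o\to L\langle o\rangle=\eta(L)\langle o\rangle\subseteq\mathrm{gr}^o\eta(L).$$

**Construction 5.1** (The sheaf $\eta_X(F)$). For $T\to X$, let $\eta_X(F)(T)$ be the set of families $s\in\prod_{t\in T}F_t$ satisfying two conditions.

- **(R1)** Each irreducible closed subset of $T$ has a smooth, affine, dense open subset on which $F$ is a local system $L$ and $s$ is an algebraic section of $\eta(L)$.
- **(R2)** On each pointed curve $(C,o)\to T$, the section $s$ has order at most zero, and its class in $\mathrm{gr}^o\eta(L)$ is $\mathrm{sp}(s(o))$.

By Theorem 4.1(1), these conditions do not depend on compactifications and are stable under pull-back. Both can be checked on an h-cover. For (R1), a function is generically algebraic if its pull-back under a dominant morphism is. For (R2), a pointed curve lifts to the cover after a ramified base change, and (A) is injective.

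Thus $\eta_X(F)$ is an $\mathcal O$-module on $X_h$. It is functorial in $F$, commutes with pull-back by construction, and has value $F_x$ on a point $x$.

**Observation 5.2.** Let $(Y,D)$ be a log pair over $X$ such that $L=F|_U$ is a local system, and let $E=\eta(L)$. Then $\eta_X(F)|_U=E\otimes\mathcal O$. Indeed, on a smooth $T\to U$, Condition (R2) says that the rational section given by (R1) has no poles and agrees with $s$ at every point. Consequently, the sections of $\eta_X(F)|_Y$ that vanish over $D$ form the sheaf $E^!$.

**Proposition 5.3** (The functor $\eta_X$). *The sheaf $\eta_X(F)$ carries a unique Higgs field that restricts to the given ones on the pieces of a stratification for $F$. With this field it is constructible, and $\eta_X$ is exact.*

*Proof.* We first work on a chart $B$ of an adapted log pair.

*Step 1: Gluing maps.* The strata of $B$ are indexed by the subsets $I\subseteq\{1,\dots,l\}$. Let $L_I$ be the restrictions of $F$, and $E_I=\eta(L_I)$. For $I\subseteq I'$, the sheaf $F$ provides transitive gluing maps $L_{I'}\to K_{I'}L_I$. Theorem 4.1 turns them into transitive morphisms of parabolic Higgs bundles
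$$\sigma:E_{I'}\to K_{I'}E_I\subseteq\mathrm{gr}^{I'}E_I.$$
On a pointed curve with generic point in the stratum $I$ and with $o$ in the stratum $I'$, the map $\mathrm{sp}$ is $\sigma$ followed by (A).

*Step 2: Constructing sections.* Fix $J\subseteq\{1,\dots,l\}$ and $\alpha\in\mathbb R^l$ with $\alpha_i=0$ for $i\in J$. A *$(J,\alpha)$-system* is a family of sections $m_I\in(E_I)_\alpha$, for $I\subseteq J$, such that the class of $m_I$ in $\mathrm{gr}^{I\cup i}E_I$ is $\sigma(m_{I\cup i})$ whenever $i\in J\setminus I$.

Any $m_J\in(E_J)_\alpha$ extends to such a system, by descending induction on $I$. Indeed, the conditions on $m_I$ prescribe each of its coefficients in a frame along certain coordinate divisors. The prescriptions agree on pairwise intersections, by transitivity of $\sigma$. They therefore extend, since the chart is affine.

Let $q\in\mathbb Q^l$ satisfy $q_i=0$ for $i\in J$ and $q_i>\alpha_i$ otherwise. Define $z^qm$ on a suitable $B_r$ to be $z^qm_I$ over the strata $I\subseteq J$, and zero over all others. This family satisfies (R1). To check (R2), take a pointed curve as in Step 1.

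- If $I\not\subseteq J$, the section vanishes on the curve.
- If $I\subseteq J$ but $I'\not\subseteq J$, it has negative order and value zero at $o$.
- If $I'\subseteq J$, then $z^q$ is a unit at $o$, and the class of $m_I$ in $\mathrm{gr}^{I'}E_I$ is $\sigma(m_{I'})$.

In each case (R2) holds, so $z^qm$ is a section of $\eta_X(F)$.

*Step 3: The filtration.* Let $\mathcal E^k\subseteq\eta_X(F)|_B$ consist of the sections vanishing over all strata with $|I|>k$. By Observation 5.2, restriction gives an injection
$$\mathcal E^k/\mathcal E^{k-1}\to\bigoplus_{|J|=k}\iota_*E_J^!.$$
It is surjective, because Step 2 lifts the generators of Lemma 2.4. Hence $\eta_X(F)$ is quasi-coherent and generated by the sections $z^qm$, and Lemma 2.6 applies to it. The graded pieces are exact in $F$, so $\eta_X$ is exact.

*Step 4: The Higgs field.* By Lemma 2.6, it suffices to show that the stratumwise Higgs fields send each generator $z^qm$ to a section of $\eta_X(F)\otimes\Omega^1$. Write them as
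$$\sum_{i\le l}\theta_i\,d\log z_i+\sum_{i>l}\theta_i\,dz_i,$$
with $\theta_i=0$ on $E_I$ for $i\in I$.

If $i\notin J$, then $\theta_im$ is again a $(J,\alpha)$-system. If $i\in J$, it is a $(J\setminus i,\alpha-\epsilon\mathbf 1_i)$-system, because $\mathrm{Res}_i$ kills the image of $\sigma$. In both cases, for $i\le l$ and small rational $\delta>0$, Step 2 shows that $z_i^{-\delta}z^q\theta_im$ is a section. The required section is then
$$\sum_{i\le l}\bigl(z_i^{-\delta}z^q\theta_im\bigr)\otimes\delta^{-1}d(z_i^\delta)+\sum_{i>l}z^q\theta_im\otimes dz_i.$$

Lemma 2.6 also shows that these local fields are unique, descend to $X$, are integrable, and are functorial in $F$ and $X$. Constructibility follows from (B) and Observation 5.2. ∎

## 6. Proof of the nonabelian Hodge correspondence

We use noetherian induction on $X$. Given a stratification, let $U=X_0$ and $Z=X\setminus U$. Let $\pi:(Y,D)\to X$ be an adapted log pair with open stratum $U$. By proper base change and adjunction, a constructible sheaf that is locally constant on $U$ is the same thing as a triple
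$$\bigl(L,\ F_Z,\ \pi^*F_Z\to(j_*L)|_D\bigr),\tag{C}$$
where $L$ is a local system on $U$ and $F_Z\in\mathsf{Cons}_Z$.

### 6.1. Proof of Theorem 3.2: Full faithfulness

A morphism $\varphi:\eta_X(F)\to\eta_X(F')$ acts on sections pointwise, by linear maps $\varphi_x:F_x\to F'_x$. In particular, $\eta_X$ is faithful. We must show that the $\varphi_x$ form a morphism of sheaves.

Take any log pair over $X$ on whose open stratum $F$ and $F'$ are local systems, with Higgs bundles $E$ and $E'$. Then $\varphi$ maps $E^!$ to $E'^!$. Applying it to $z^qe_k$ and letting $q$ decrease to $\alpha_k$, we find $\varphi(e_k)\in E'_{\alpha_k}$. So $\varphi$ is a morphism in $\mathsf P^0$. By Theorem 4.1, the $\varphi_x$ form a morphism of local systems on the open stratum.

On a pointed curve, any $v\in F_o$ is the value of a local section of $\eta_X(F)$: lift $\mathrm{sp}(v)$ to $E_0$. Condition (R2) for its image shows that $\varphi$ commutes with $\mathrm{sp}$.

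Now choose a stratification for both sheaves. The $\varphi_x$ form a morphism on $U$, and by induction on $Z$. They respect the gluing maps in (C), because $(j_*L')_y$ injects into $(\gamma^*L')\langle o\rangle$ for any pointed curve through $y$ that meets $U$. ∎

### 6.2. Proof of Theorem 3.2: Essential surjectivity

Let $(\mathcal E,\theta)\in\mathsf{CHiggs}_X$.

*Step 1: Choice of a stratification.* By Lemma 2.4 and Theorem 4.1(1), the isomorphism of Definition 3.1 pulls back along morphisms of log pairs. Noetherian induction thus gives a stratification in which each $X_a$ is the open stratum of a log pair $(Y_a,D_a)$ as in that definition.

Let $(Y',D')$ be any log pair over $X$ whose open stratum $U'$ maps into $X_a$. We claim that
$$\mathcal I_{D'}\mathcal E|_{Y'}\cong E'^!\quad\text{for some }E'\in\mathsf P^0(Y',D').\tag{D}$$
This holds on a blow-up $Y''\to Y'$ that is isomorphic over $U'$ and maps to $Y_a$. By Theorem 4.1, the parabolic Higgs bundle on $Y''$ is the pull-back of some $E'$. Both sides of (D) map to $j'_*(E'\otimes\mathcal O)$. These maps are injective with the same image, as can be checked on the h-cover $Y''$. This proves (D).

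In particular, each stratum $S$ of the adapted log pair $(Y,D)$ carries a bundle $E_S$ with $\mathcal I_{\partial S}\mathcal E|_{\bar S}=E_S^!$. Write $E=E_U=\eta(L)$. By induction, $\mathcal E|_Z=\eta_Z(F_Z)$. It remains to find the gluing map in (C).

*Step 2: Extending sections.*

**Claim 6.1.** *Let $B$ be a chart of $Y$.*

1. *Every section of $\mathcal E$ over $\bar S\times_YB_r$ extends to $B_r$.*
2. *If $s\in\mathcal E(B_r)$ restricts over $U$ to $z^qe$, with $e\in E(B\cap U)$, then $e\in E_q$.*
3. *On a pointed curve with generic point over $S$, a section of $\mathcal E$ that vanishes at $o$ has negative order as a section of $E_S$.*

*Proof.* For (1), add strata $S'$ in order of increasing dimension. By (B), the obstruction to extending from $\partial S'$ to $\bar S'$ lies in $H^1(\bar S'\times_YB_r,E^!_{S'})$. The reduction of this scheme is smooth and affine, so the group vanishes by Lemma 2.5. The extension glues with the section already constructed, since finite closed covers are h-covers.

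For (2), note that $z^{\delta\mathbf 1}s$ lies in $\mathcal I_D\mathcal E=E^!$ for all rational $\delta>0$. Item (3) follows from (B) and Lemma 2.4. ∎

*Step 3: The gluing map.* Let $y\in S$ and $v\in\mathcal E(y)=E_S(y)$. By Claim 6.1(1), $v=s(y)$ for a section $s$ on a chart at $y$. By Claim 6.1(2), $s|_U\in E_0$. Define
$$\sigma_y(v)\in\mathrm{gr}^SE(y)$$
to be the class of $s|_U$. This is independent of $s$, by Claim 6.1(3) and the injectivity of (A). Lifting a frame shows that $\sigma$ is algebraic along $S$. Over $U$, it is the identity.

**Claim 6.2.** *The map $\sigma$ is a morphism of parabolic Higgs bundles $E_S\to K_SE$.*

*Proof.* We may assume $S\ne U$. Consider the divisorial valuation given by blowing up $\bar S$. Extend it to an algebraic closure of $\mathbb C(Y)$, and let $(R,\mathfrak m)$ be the valuation ring. Then
$$\mathfrak m\mathcal E_R=E^!_R,\qquad\mathcal E_R/\mathfrak m\mathcal E_R=E_S\otimes R/\mathfrak m.$$

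Let $\xi$ be a logarithmic vector field on a chart $B$ at a point of $S$. It lifts to a logarithmic vector field on the blow-up. Since ramification is tame, it extends to a derivation of $R$ preserving $\mathfrak m$. Contracting $\theta$ with $\xi$ gives an endomorphism $\theta_\xi$ of $\mathcal E_R$. Modulo $\mathfrak m$, this is the contraction $\theta_{S,\xi}$ of the Higgs field of $E_S$ with $\xi|_S$.

Given $s\in\mathcal E(B)$, choose $s'\in\mathcal E(B)$ extending $\theta_{S,\xi}(s|_S)$. Then $\theta_\xi s-s'\in E^!_R$. By Lemma 2.4, the section $\theta_\xi(s|_U)-s'|_U$ of $E_0$ has class zero in $\mathrm{gr}^SE$. Taking $\xi=z_i\partial_i$ with $i\le l$, for which $\xi|_S=0$, we see that the residues kill the image of $\sigma$. Taking $\xi=\partial_i$ with $i>l$, we see that $\sigma$ commutes with the Higgs fields.

It remains to consider a chart $B$ at a point of $\partial S$. Let $e$ be a frame vector of $E_S$, of weight $\alpha$. Choose a rational $q$ with $q_i=0$ for $i\in I(S)$ and $q_i>\alpha_i$ otherwise. Extend the section $z^qe$ of $E^!_S$ to $s\in\mathcal E(B_r)$. By averaging, we may assume that $s$ transforms under the Galois group like $z^q$.

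Away from the $D_i$ with $i\notin I(S)$, the section $z^{-q}s$ then descends to $B$ and extends $e$. Its restriction to $U$ lies in $E_q$, by Claim 6.1(2). Hence $\sigma(e)\in(\mathrm{gr}^SE)_q$. Now let $q$ decrease to $\alpha$. ∎

By Theorem 4.1, we may now regard $\sigma_y$ as a map to $E\langle y\rangle=(j_*L)_y$.

**Claim 6.3.** *The maps $\sigma_y$ define a morphism of Higgs sheaves $\mathcal E|_Y\to\eta_Y(j_*L)$.*

*Proof.* Condition (R1) holds because $\sigma$ is algebraic on strata. For (R2), let $s$ be a section on a pointed curve $\gamma:(C,o)\to(Y,y)$ with generic point over $S$. Near $o$, write $s=\gamma^*\tilde s+s'$, where $\tilde s\in\mathcal E(B)$ and $s'(o)=0$.

The section $\sigma(s')$ vanishes at $o$ and has negative order, by Claims 6.1(3) and 6.2. It thus satisfies (R2).

On $S$, the section $\sigma(\tilde s)$ is the class of $\tilde s|_U$ in $(K_SE)_0$. Since $K_SE$ is locally a direct summand of $\mathrm{gr}^SE$, the class of this section at $y$ is $\sigma_y(\tilde s(y))$. By Theorem 4.1, this is (R2) for $\sigma(\gamma^*\tilde s)$.

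Compatibility with the Higgs fields follows from Claim 6.2 and Lemma 2.6. ∎

*Step 4: End of proof.* Restrict $\sigma$ to $D$. By full faithfulness, it comes from a morphism $\pi^*F_Z\to(j_*L)|_D$. Let $F$ be the constructible sheaf defined by this triple. Its stalks are the spaces $\mathcal E(x)$, and the natural map $\pi^*F\to j_*L$ is $\sigma$.

The values of any section $s$ of $\mathcal E$ form a section of $\eta_X(F)$. Condition (R1) is clear. Condition (R2) holds for curves over $Z$ by the choice of $F_Z$. Any other curve lifts to $Y$, and there (R2) for $s$ is the same as (R2) for $\sigma(s)$.

The resulting map $\mathcal E\to\eta_X(F)$ respects Higgs fields by Lemma 2.6. It is an isomorphism over $Z$. Over $Y$, it is an isomorphism on the subsheaves $E^!$ and on the restrictions to $D$, hence an isomorphism by (B). Since $Y\sqcup Z\to X$ is an h-cover, $\mathcal E\cong\eta_X(F)$. ∎

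### 6.3. Proof of Theorem 3.2: End of proof

Item (1) was shown in Section 5.

For (2), a local system gives a locally free sheaf, by Observation 5.2 applied with $D=0$ on a smooth projective cover. Conversely, suppose that $\eta_X(F)$ is locally free. Then $\dim F_x$ is locally constant. All maps $\mathrm{sp}$ are injective, since an element of the kernel would give a section on a curve supported at one point. On an adapted log pair, $F\to j_*L$ is therefore injective with $\dim F_y=\operatorname{rank}L$ for all $y$. So $L$ has trivial local monodromy, and $F=j_*L$ is a local system there. A constructible sheaf that becomes locally constant under a proper surjection is locally constant.

For (3), let $\mathcal G$ be the Higgs bundle of [GKPT19]. By [GKPT19, Thm. 3.5], its pull-backs to projective manifolds, including points, are compatibly identified with Simpson's bundles. Its h-sheafification and $\eta_X(F)$ are therefore both subsheaves of $T\mapsto\prod_{t\in T}F_t$. By Theorem 4.1(3), they and their Higgs fields agree on a resolution of $X$, which is an h-cover. ∎

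## 7. Proof of Theorem 3.4 ("Direct images")

*Step 1: Dévissage.* Since $\Phi(\mathbb C)=\Omega^\bullet$, the functor $\Phi$ gives maps
$$\rho:H^k(X^{an},F)=\mathrm{Hom}(\mathbb C,F[k])\to\mathrm{Hom}(\Omega^\bullet,\Phi(F)[k])=\mathbb H^k(X_h,\Phi(F)).$$
They are compatible with pull-back, long exact sequences and composition. We first prove that $\rho$ is bijective.

The category $D^b_c(X,\mathbb C)$ is generated by the sheaves $g_*j_!L$, where $g:(Y,D)\to X$ is a log pair whose open stratum is a piece of a stratification, and $L$ is irreducible. The complex $\Phi(g_*j_!L)$ is the direct image of its restriction to $g(Y)$, and it vanishes over $g(D)$. The Mayer–Vietoris sequence of Fact 2.2(2) gives
$$\Phi(g_*j_!L)\cong Rg_*\Phi(j_!L).\tag{E}$$
It thus suffices to treat $j_!L$ on $Y$. With $E=\eta(L)$, Lemma 2.5 gives
$$R\nu_*\Phi(j_!L)=\bigl(E_{<0}\otimes\Omega^\bullet_Y(\log D),\theta\bigr).\tag{F}$$

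*Step 2: Injectivity.* Consider first $(\mathbb P^1,D)$ with $D=\{0,\infty\}$. A non-split self-extension of $\mathbb C_U$ corresponds to the self-extension of $(\mathcal O,0)$ given by a non-zero multiple of $dz/z$. Its connecting map is the middle arrow in
$$H^0(D,\mathbb C)\to H^1_c(U,\mathbb C)\to H^2_c(U,\mathbb C)\to H^2(\mathbb P^1,\mathbb C).$$
By (F), the corresponding Dolbeault composite is, up to a non-zero scalar,
$$H^0(\mathcal O_D)\to H^1(\mathcal O_{\mathbb P^1}(-D))\xrightarrow{dz/z}H^1(\Omega^1_{\mathbb P^1}),$$
which is non-zero. So $\rho\ne0$ on $H^2(\mathbb P^1,\mathbb C)$.

Restricting to a line, we see that $\rho$ sends the hyperplane class of any projective space to a non-zero multiple of the Dolbeault hyperplane class. By multiplicativity, $\rho$ is injective on $H^{2n}(Y,\mathbb C)$, where $n=\dim Y$.

Now let $0\ne a\in H^k(Y,j_!L)$. Verdier duality gives $b:j_!L\to\mathbb C[2n-k]$ with $b\circ a\ne0$. Then $\Phi(b)\circ\rho(a)=\rho(b\circ a)\ne0$, so $\rho(a)\ne0$.

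*Step 3: Counting dimensions.* Write $L=P^1$ and $E=P^0$ with $P$ pure. The dual of $E_{<0}$ is $(E^*)_0(D)$. By Serre duality, the $k$-th hypercohomology of (F) is therefore dual to $H^{2n-k}((P^*)^0)$.

By the proof of Lemma 4.4, this space and $H^{2n-k}((P^*)^1)=H^{2n-k}(U,L^*)$ are two fibres of one vector bundle on $\mathbb P^1$. The latter space is dual to $H^k_c(U,L)$. So the source and target of $\rho$ have the same dimension. Hence $\rho$ is bijective, for all $X$ and $F$.

*Step 4: The relative case.* Let $M$ be the cone of $\Phi(Rf_*F)\to Rf_*\Phi(F)$. Direct images for the h-topology commute with restriction. Proper base change and Step 3 therefore show that
$$R\Gamma(T_h,M)=0\quad\text{for every projective }T\to X.\tag{G}$$
Every scheme over $X$ is h-covered by open subsets of projective manifolds $T$ over $X$. It thus suffices to prove that $M_T=R\nu_*(M|_T)$ vanishes for such $T$. We use induction on $d=\dim T$, the case $d=0$ being (G).

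By (E), $M|_T$ is built by cones from finitely many complexes $Rg_*\Phi(j_!L)$, for log pairs $g:(Y,D)\to T$. In particular, $M_T$ is a bounded complex with coherent cohomology, by (F). Fix a very ample $\mathcal O_T(1)$ and a general divisor $G\in|\mathcal O_T(d+1)|$. Then $G$ is smooth and all $D+g^*G$ are reduced snc divisors.

For $0\le k\le d$, let $\mathcal J_k\subseteq\mathcal O$ be generated h-locally by the powers $z^q$ with $q>k/(d+1)$, where $z$ is an equation for $G$. Thus $\mathcal J_0=\mathcal I_G$. After adjoining all roots of $z$, each $\mathcal J_k$ is a filtered colimit of free modules. Tensoring with it is therefore exact and, by Fact 2.2(2), commutes with $Rg_*$. We obtain two statements by checking them on the complexes $Rg_*\Phi(j_!L)$.

- By (B), the cone of $M\otimes\mathcal J_0\to M$ is $\iota_*(M|_G)$.
- The map $R\nu_*(M\otimes\mathcal J_k)\to R\nu_*(M\otimes\mathcal J_0)$ is an isomorphism. Indeed, Lemma 2.5 gives $R\nu_*(E^!\otimes\mathcal J_k\otimes\Omega^p)=E_{<0}(-g^*G)\otimes\Omega^p_Y(\log(D+g^*G))$, independently of $k$.

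Since $M_G=0$ by induction, we get $R\nu_*(M\otimes\mathcal J_k)\cong M_T$.

Let $T'\to T$ be the cyclic cover of degree $d+1$ branched along $G$. On $T'$, the sheaf $\mathcal J_k(k)$ is isomorphic to $\mathcal J_0$. By Fact 2.2(2), $R\Gamma(T,M_T(k))$ is thus a direct summand of $R\Gamma(T'_h,M\otimes\mathcal J_0)$. This vanishes by (G), applied to $T'$ and to the preimage of $G$.

Hence $R\Gamma(T,M_T(k))=0$ for $0\le k\le d$. Push forward along a finite linear projection $T\to\mathbb P^d$. Since $\mathcal O,\dots,\mathcal O(-d)$ generate the derived category of $\mathbb P^d$, we conclude that $M_T=0$. ∎
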